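\documentclass[]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\J}{\mathcal J}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
{\large {\bf The Fastest Spectral Decay of Time and Frequency Limiting Operators.}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 0.5cm

\noindent{\bf Abstract}--- Let $\Q_{S,\Omega}$ be the operator that limits a function to a set $S$ in time and to a set $\Omega$ in frequency. For two intervals, its eigenvalues fall from $1$ to $0$ near the index $N=|S||\Omega|$, at a speed which is known with great precision. We show that, measured by the Fredholm determinant, this fall is asymptotically the fastest one among all pairs of measurable sets. More precisely, for arbitrary $S,\Omega\subset\R$ and real $s=o(N)$,
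$$\ln\det\big(I+(e^s-1)\Q_{S,\Omega}\big)\geq sN+(1-o(1))\,\frac{s^2}{2\pi^2}\ln\frac{N}{1+|s|},$$
where the error term does not depend on the sets, and intervals give equality. In dimension $d$ we prove the corresponding bound of order $s^2N^{1-1/d}\ln(N^{1/d}/(1+|s|))$, which is optimal. We deduce universal lower bounds for the tails of the spectrum, and the sharp bound $(\frac13-o(1))\ln N$ for the entanglement entropy of free fermions with an arbitrary region and an arbitrary Fermi sea on the line. The proof turns a nearly optimal set into a very accurate approximation of $\sqrt x$, whose poles are given by the eigenvalues.

\section{Introduction}

Let $S,\Omega\subset\R^d$ be measurable sets of finite positive measure, and let $\widehat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$. We write $P_S$ for the multiplication by $\mathbf 1_S$, and $\Pi_\Omega$ for the orthogonal projection of $L^2(\R^d)$ onto the functions with spectrum in $\Omega$. The time and frequency limiting operator
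$$\Q_{S,\Omega}=\Pi_\Omega P_S\Pi_\Omega$$
is a positive contraction with trace $N=|S||\Omega|$. Its eigenvalues $\lambda_0\geq\lambda_1\geq\cdots$ do not change if the two sets are translated, exchanged, or dilated by inverse factors. When $S$ and $\Omega$ are intervals, the eigenfunctions are the prolate spheroidal wave functions of Slepian and Pollak \cite{SP}, with bandwidth $c=\pi N/2$.

For intervals, the passage of the eigenvalues from $1$ to $0$ is well understood. Landau and Widom \cite{LW} proved that, for fixed $s$,
\begin{equation}\label{LW}
\#\Big\{n:\lambda_n>\frac1{1+e^{s}}\Big\}=N+\frac{s}{\pi^2}\ln N+o(\ln N).
\end{equation}
Bonami and Karoui \cite{BK} determined $\ln\lambda_n$ up to $O(\ln n)$ for all $n\geq N$, in terms of elliptic integrals. Their formula gives in particular
\begin{equation}\label{BK}
\ln\frac1{\lambda_n}\sim\frac{\pi^2(n-N)}{\ln\big(N/(n-N)\big)},\qquad \ln^2N\ll n-N\ll N.
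\end{equation}
Further estimates are in \cite{KRD,Ku}, and asymptotics of the associated determinants are in \cite{BW,BDIK,Az}. This fast decay is what allows one to treat signals that are almost limited in time and in frequency as a space of dimension $N$.

It is then natural to ask whether some other pair of sets, with the same value of $N$, could have a faster decay. Most of the literature on general sets goes in another direction. The Widom formula \cite{So} and the bounds of Kulikov and Dam Larsen \cite{KDL} concern the dilates of fixed sets with some regularity, and their constants or remainders depend on these sets. On the extremal question, Abreu and Speckbacher \cite{AS} have recently proved the conjecture of Donoho and Stark \cite{DS}: if $\Omega$ is an interval, then $\lambda_0$ is largest when $S$ is an interval. When both sets are free, one has Nazarov's inequality $1-\lambda_0\geq C^{-1}e^{-CN}$, see \cite{Na} and \cite{Ja} for higher dimensions, where the constant is not sharp. One difficulty is that two scattered sets may resonate with each other, as a Dirac comb does with its Fourier transform.

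We answer the question in terms of the function
\begin{equation}\label{defGamma}
\Gamma_{S,\Omega}(s)=\ln\det\big(I+(e^s-1)\Q_{S,\Omega}\big)-sN,\qquad s\in\R.
\end{equation}
It is nonnegative, and it would vanish if all the eigenvalues were $0$ or $1$. Its derivative is
$$\Gamma_{S,\Omega}'(s)=\sum_n\frac{\lambda_n}{\lambda_n+e^{-s}(1-\lambda_n)}-N,$$
a smoothed form of the count \eqref{LW}, minus $N$. So large positive values of $s$ test the eigenvalues down to $e^{-s}$, and large negative values test them up to $1-e^{-|s|}$. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all measurable $S,\Omega\subset\R$ of finite measure and all real $s$ with $L:=\ln\frac{N}{1+|s|}\geq2$,
\begin{equation}\label{lower}
\Gamma_{S,\Omega}(s)\geq\frac{s^2}{2\pi^2}\big(L-CL^{3/4}\big).
\end{equation}
If $S$ and $\Omega$ are intervals, then $\Gamma_{S,\Omega}(s)\leq\frac{s^2}{2\pi^2}(L+C\ln L)$.
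\end{theorem}

Thus intervals are asymptotically extremal among all pairs of sets, in the whole range $s=o(N)$. To our knowledge, no bound with the sharp constant in the transition region was known when both sets are arbitrary. In higher dimensions we obtain the optimal order.

\begin{theorem}\label{maind}
There is an absolute constant $C_0$ such that, for all $d\geq1$, all measurable $S,\Omega\subset\R^d$ of finite measure and all real $s$ with $N^{1/d}\geq C_0(1+|s|)$,
$$\Gamma_{S,\Omega}(s)\geq 6^{-d-2}\,s^2\,N^{1-1/d}\,\ln\frac{N^{1/d}}{1+|s|}.$$
\end{theorem}

Here is an informal account of how the constant $\pi^{-2}$ appears, although no differential operator is available. Take a nearly optimal set $S$. Choose a translate of it whose union and intersection with $S$ change $N$ by $\pm\frac12$. These two sets are again nearly optimal. This forces the three determinants, as functions of $x=e^s$, to be almost in geometric progression with ratio $\sqrt x$. From them we build an approximation of $\sqrt x$, with relative error about $e^{-2L}$, whose poles are among the points $1-1/\lambda_n$. As in the theory of Zolotarev and Newman \cite{Ak,Ne}, such an accuracy needs $L/\pi^2$ poles per unit length of $\ln|x|$. This is the density in \eqref{LW}.

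The first consequence concerns the tails of the spectrum. We put
$$\delta_n=\sum_{k\geq n}\lambda_k\quad\mbox{if }n\geq N,\qquad\qquad \delta_n=\sum_{k<n}(1-\lambda_k)\quad\mbox{if }n\leq N.$$

\begin{corollary}\label{decay}
Let $\mu=|n-N|/N^{1-1/d}$ and $\Lambda=\ln\frac{N^{1/d}}{1+\mu}$. There are constants $K_d$ and $\Lambda_d$ such that, for all $S,\Omega\subset\R^d$ and all $n$ for which $\Lambda\geq\Lambda_d$,
$$\delta_n\geq\exp\Big(-1-K_d\,\frac{\mu}{\Lambda}\Big).$$
One may take for $K_1$ any number larger than $2\pi^2$, with $\Lambda_1$ depending on it.
\end{corollary}

So on the line the exponent \eqref{BK} is a universal bound for the tail, up to a factor $2$. The second consequence concerns the function $h(\lambda)=-\lambda\ln\lambda-(1-\lambda)\ln(1-\lambda)$. The sum $\sum h(\lambda_n)$ is the entanglement entropy of the region $S$ in the free Fermi gas with Fermi sea $\Omega$, and $\sum\lambda_n(1-\lambda_n)$ is the variance of the number of particles in $S$, see \cite{GK}.

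\begin{corollary}\label{entropy}
For all $S,\Omega\subset\R$ with $N\geq3$,
$$\sum_n h(\lambda_n)\geq\frac13\ln N-C(\ln N)^{3/4},\qquad \sum_n\lambda_n(1-\lambda_n)\geq\frac1{\pi^2}\ln N-C(\ln N)^{3/4}.$$
For $S,\Omega\subset\R^d$ and $N$ large in terms of $d$, both sums are at least $a_dN^{1-1/d}\ln N$, where $a_d>0$ depends only on $d$.
\end{corollary}

The constants $\frac13$ and $\frac1{\pi^2}$ are those of two intervals \cite{LW,KDL}.

\begin{remark}
Several classical ideas enter the proof. The passage to the union and the intersection with a translate goes back to Kemperman's proof of Kneser's inequality \cite{Ke}, see also \cite{Tao}. Amrein and Berthier \cite{AB} enlarged sets by small translations in the present context. Concavity is derived from strong subadditivity in a similar way for entanglement entropy in \cite{CH}. Zolotarev's problem was used by Karnik, Romberg and Davenport \cite{KRD} to bound the transition region of two intervals from above. Here it gives a bound from below, for all sets.
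\end{remark}

The paper is arranged as follows. Section 2 describes the behavior of $\Gamma_{S,\Omega}$ under unions, intersections and slicing. Section 3 contains the proofs of the lower bounds and of the corollaries. Section 4 gives examples, including the upper bound for intervals and a version of \eqref{lower} for Toeplitz matrices.

We drop the subscripts $S$ and $\Omega$ when no confusion is possible. The letter $C$ denotes absolute constants, which may change from line to line.

\section{Estimates of the determinant $\Gamma_{S,\Omega}(s)$.}

It is convenient to use a logarithmic scale for the eigenvalues. For $\lambda_k>0$ we put
$$\sigma_k=\ln\frac{1-\lambda_k}{\lambda_k},\qquad \nu(\tau)=\#\{k:\sigma_k<\tau\},\qquad \theta(v)=\frac{e^v}{(1+e^v)^2}.$$
The value $\sigma_k=-\infty$ is allowed. The function $\theta$ is even, has integral $1$, and satisfies $|\theta'|\leq\theta$. Hence every $g=\theta*m$, with $m$ a positive measure, satisfies
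\begin{equation}\label{harnack}
g(s')\leq e^{|s-s'|}g(s).
\end{equation}
The entire function
$$F(z)=\det\big(I+(e^z-1)\Q_{S,\Omega}\big)=\prod_k\big(1-\lambda_k+\lambda_ke^z\big)$$
vanishes exactly at the points $\sigma_k+i\pi$, modulo $2\pi i$. For $|\operatorname{Im}z|<\pi$ we have
\begin{equation}\label{logder}
\frac{F'(z)}{F(z)}=\sum_k\frac1{1+e^{\sigma_k-z}}=\int_\R\theta(z-\tau)\nu(\tau)\,d\tau .
\end{equation}
Since $\Gamma(s)=\ln F(s)-Ns$, it follows that
\begin{equation}\label{second}
\Gamma(0)=\Gamma'(0)=0,\qquad\Gamma'=\theta*\nu-N,\qquad \Gamma''(s)=\theta'*\nu(s)=\sum_k\theta(s-\sigma_k).
\end{equation}
In particular $\Gamma$ is convex and nonnegative, and $\Gamma''$ satisfies \eqref{harnack}. By Taylor's formula,
\begin{equation}\label{weight}
\Gamma(s)=\sum_kw_s(\sigma_k),\qquad w_s(\sigma)=\int_0^s(s-t)\,\theta(t-\sigma)\,dt .
\end{equation}
The weight $w_s$ also satisfies \eqref{harnack}, and
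\begin{equation}\label{wbounds}
\int_\R w_s(\sigma)\,d\sigma=\frac{s^2}2,\qquad 0\leq w_s\leq\min\Big(|s|,\frac{s^2}8\Big)\leq\frac{2s^2}{1+|s|}.
\end{equation}

The first lemma is a form of the Hadamard--Fischer inequality.

\begin{lemma}\label{submod}
For fixed $\Omega$ and all real $s$,
$$\Gamma_{S\cup S'}(s)+\Gamma_{S\cap S'}(s)\leq\Gamma_S(s)+\Gamma_{S'}(s),\qquad |\Gamma_S(s)-\Gamma_{S'}(s)|\leq2e^{|s|}|S\triangle S'||\Omega|.$$
\end{lemma}

\begin{proof}
Let $\gamma=e^s-1$, $A=\Q_{S\setminus S'}$ and $B=\Q_{S'\setminus S}$. For $0\leq u,v\leq1$, the operator $Y=I+\gamma(\Q_{S\cap S'}+uA+vB)$ is bounded below by $\min(1,e^s)$. We have
$$\partial_u\partial_v\ln\det Y=-\gamma^2\tr(Y^{-1}AY^{-1}B)\leq0 .$$
Integration over the unit square gives the first inequality, because the term $sN$ is additive in $S$. The second one follows from $|\partial_u\ln\det Y|\leq e^{|s|}\tr A$ and the same bound in $v$.
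\end{proof}

Assume now that $d=1$, $|\Omega|=1$ and $|S|>\frac12$. The function $a\mapsto|S\setminus(S+a)|$ is continuous, vanishes at $0$ and tends to $|S|$ at infinity. So it takes the value $\frac12$ at some point $a$. We then call the pair
$$S^+=S\cup(S+a),\qquad S^-=S\cap(S+a),\qquad |S^\pm|=|S|\pm\tfrac12,$$
a \emph{half-step} of $S$. The objects attached to $S^\pm$ are written $\Gamma^\pm$, $F^\pm$, $\nu^\pm$. We define
$$G=2\Gamma-\Gamma^+-\Gamma^-,\qquad\Delta=\frac{\Gamma^+-\Gamma^-}2,\qquad q=G+\frac{\Delta'^2}{2(1+|\Delta'|)} .$$
Since $\Gamma_{S+a}=\Gamma_S$, Lemma \ref{submod} gives $G\geq0$. By the min-max principle, the functions $D^+=\nu^+-\nu$ and $D^-=\nu-\nu^-$ are nonnegative. With $D=D^++D^-$, we get from \eqref{second}
\begin{equation}\label{flux}
\theta*D=1+2\Delta',\qquad (\Gamma^+)''+(\Gamma^-)''=2\Gamma''+\theta'*(D^+-D^-)\leq2\Gamma''+1+2|\Delta'| .
\end{equation}

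The next lemma is needed only for Theorem \ref{maind}. It combines Berezin's trace inequality with the layer decomposition that Lov\'asz \cite{Lo} used for submodular functions. Write $\R^d=\R^{d_1}\times\R^{d_2}$, with time variables $(x,y)$ and frequency variables $(\xi,\eta)$. Put
$$S_y=\{x:(x,y)\in S\},\quad\Omega_\xi=\{\eta:(\xi,\eta)\in\Omega\},\quad B_t=\{y:|S_y|>t\},\quad A_t=\{\xi:|\Omega_\xi|>t\}.$$

\begin{lemma}\label{slicing}
For all real $s$,
$$\Gamma_{S,\Omega}(s)\geq\int_0^\infty\!\!\int_{\R^{d_1}}\Gamma_{B_t,\Omega_\xi}(s)\,d\xi\,dt\qquad\mbox{and}\qquad\Gamma_{S,\Omega}(s)\geq\int_0^\infty\!\!\int_{\R^{d_2}}\Gamma_{S_y,A_t}(s)\,dy\,dt .$$
\end{lemma}

\begin{proof}
The two inequalities are exchanged by the symmetry between time and frequency, so we prove the first one. If $B_t'$ is attached to another set $S'$, then $\int_0^\infty|B_t\triangle B_t'|\,dt\leq|S\triangle S'|$. By Lemma \ref{submod}, both sides are therefore continuous in $S$ and in $\Omega$, and we may assume that these sets are finite unions of boxes. Then $S$ is a finite union of sets $S_j=X_j\times Y_j$, where the $Y_j$ are disjoint and $|X_1|\geq|X_2|\geq\cdots$. Let $Z_j=\R^{d_1}\times Y_j$. The subscript $<j$ will denote the union over the smaller indices.

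Let $M=I+(e^s-1)\Pi_\Omega$. For disjoint sets $X$ and $Y$, let $M_{X|Y}$ be the Schur complement, that is, the operator on $L^2(X)$ with quadratic form
$$f\mapsto\min_{g\in L^2(Y)}\langle M(f+g),f+g\rangle .$$
It decreases when $Y$ increases. If both sets have finite measure, its determinant is $F_{X\cup Y}(s)/F_Y(s)$. Hence
$$\ln F_{S,\Omega}(s)=\sum_j\tr\ln M_{S_j|S_{<j}}\geq\sum_j\tr\ln M_{S_j|Z_{<j}}\geq\sum_j\tr\big(P_{S_j}\ln (M_{Z_j|Z_{<j}})P_{S_j}\big).$$
In the last step we used that $M_{S_j|Z_{<j}}$ is a compression of $M_{Z_j|Z_{<j}}$, and that the logarithm is operator concave.

The operator $\ln M_{Z_j|Z_{<j}}$ is a Fourier multiplier in $x$. Its symbol is the operator $\ln M^\xi_{Y_j|Y_{<j}}$, where $M^\xi=I+(e^s-1)\Pi_{\Omega_\xi}$. This symbol vanishes outside a bounded set and takes finitely many values, all of trace class. So the $j$-th term of the last sum equals
$$|X_j|\int\tr\ln M^\xi_{Y_j|Y_{<j}}\,d\xi=|X_j|(g_j-g_{j-1}),\qquad g_j=\int\ln F_{Y_1\cup\cdots\cup Y_j,\,\Omega_\xi}(s)\,d\xi .$$
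A summation by parts gives $\ln F_{S,\Omega}(s)\geq\int_0^\infty\!\int\ln F_{B_t,\Omega_\xi}(s)\,d\xi\,dt$. It remains to subtract $sN=s\int_0^\infty\!\int|B_t||\Omega_\xi|\,d\xi\,dt$.
\end{proof}

\section{Sharp lower estimates for the decay of the eigenvalues $\lambda_n$.}

In this section we prove \eqref{lower}, Theorem \ref{maind} and the two corollaries. For \eqref{lower}, we fix $\Omega\subset\R$, normalized by $|\Omega|=1$, a set $S_0$ with $|S_0|=N$, and a number $s_0\neq0$. We use the notation
$$T=1+|s_0|,\qquad L=\ln\frac NT,\qquad\ell=2\sqrt L,\qquad R=L^{-1/4},\qquad U=Te^{3\ell}.$$
Since $\Gamma\geq0$, we may assume that $L$ is larger than any prescribed absolute constant. We may also assume that
\begin{equation}\label{assume}
\Gamma_{S_0}(s_0)\leq s_0^2L,
\end{equation}
for otherwise there is nothing to prove.

\medskip
\noindent{\bf Sketch of the proof.} We cannot say anything about the position of the eigenvalues of $S_0$ itself. In the first step we replace $S_0$ by a set $S$ that is essentially as good, and that has a half-step for which $q$ is of size about $e^{-2L}$ on average. In the second step we show that, wherever $q$ is so small, the points $\sigma_k$ have density at least $L/\pi^2-CL^{3/4}$. In the third step we integrate this density against the weight in \eqref{weight}.

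\medskip
\noindent{\bf First step: choice of a nearly optimal set.}
\smallskip

A set that nearly minimizes $\Gamma(s_0)$ would give information on $G(s_0)$ only. To control $G$ and $\Delta'$ on a whole interval, we add a bounded term made from the Moreau envelope of $\Gamma$. Let
$$m_S(u)=\min_{s\in\R}\Big(\Gamma_S(s)+\frac{(s-u)^2}2\Big),\qquad\J(S)=\frac{\Gamma_S(s_0)}{s_0^2}+\frac1{U^3}\int_{-U}^Um_S(u)\,du .$$
The choice $s=0$ shows that $0\leq m_S(u)\leq u^2/2$. So for every set $S$,
\begin{equation}\label{close}
0\leq\J(S)-s_0^{-2}\,\Gamma_S(s_0)\leq\tfrac13 .
\end{equation}

\begin{lemma}\label{gain}
For every half-step of $S$,
$$2\J(S)-\J(S^+)-\J(S^-)\geq U^{-3}\int_{\{s\,:\,|s+\Gamma'(s)|\leq U\}}q(s)\,ds .$$
\end{lemma}

\begin{proof}
The minimum in $m_S(u)$ is attained at the point $s$ such that $u=s+\Gamma'(s)$. We test $m_{S^+}(u)$ at $s-t$ and $m_{S^-}(u)$ at $s+t$, where $|t|\leq\frac12$. By \eqref{harnack}, we have $(\Gamma^\pm)''\leq2(\Gamma^\pm)''(s)$ within distance $\frac12$ of $s$. Taylor's formula and \eqref{flux} then give
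$$m_{S^+}(u)+m_{S^-}(u)\leq2m_S(u)-G(s)-2t\Delta'(s)+2t^2A,\qquad A=1+\Gamma''(s)+|\Delta'(s)| .$$
We take $t=\Delta'(s)/(2A)$. Since $A\leq(1+\Gamma'')(1+|\Delta'|)$ and $G\geq0$, we obtain
$$2m_S(u)-m_{S^+}(u)-m_{S^-}(u)\geq G(s)+\frac{\Delta'(s)^2}{2A}\geq\frac{q(s)}{1+\Gamma''(s)} .$$
Now integrate over $|u|\leq U$, using $du=(1+\Gamma''(s))\,ds$. The first term of $\J$ contributes $s_0^{-2}G(s_0)\geq0$.
\end{proof}

Let $I_0$ be the segment with endpoints $0$ and $(1-1/L)s_0$, and let $I_r$ be its $r$-neighborhood.

\begin{lemma}\label{select}
There are a set $S$ and a half-step of $S$ such that
$$\Gamma_S(s_0)\leq\Gamma_{S_0}(s_0)+4s_0^2\qquad\mbox{and}\qquad\int_{I_{2\ell}}q(s)\,ds\leq CL^2\,T\,e^{9\ell-2L}.$$
\end{lemma}

\begin{proof}
Let $M$ be the integer part of $N$. For integers $|j|\leq M$, put
$$J_j=\inf\{\J(S):|S|=N+j/2\}.$$
Every set in this infimum has a half-step, so the sequence $(J_j)$ is concave by Lemma \ref{gain}. It is nonnegative, and $J_0\leq L+1$ by \eqref{assume} and \eqref{close}. These facts imply that $J_j\leq(1+|j|/M)J_0$, and that the increments of the sequence are at most $CL/M$ in absolute value for $|j|\leq M/2$.

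So the nonnegative numbers $2J_j-J_{j+1}-J_{j-1}$, for $|j|\leq M/L$, have a sum at most $CL/M$. We choose such a $j$ for which this number is at most $CL^2/N^2$. Note that $J_j\leq J_0+2$. We then take a set $S$ with $|S|=N+j/2$ and $\J(S)\leq J_j+N^{-2}$, and any half-step of $S$. The first claim follows from \eqref{close}, and we have
\begin{equation}\label{smallgain}
2\J(S)-\J(S^+)-\J(S^-)\leq CL^2/N^2 .
\end{equation}

We now check that $|s+\Gamma'(s)|\leq U$ on $I_{2\ell}$. Let $s\in I_0$ and $b=|s_0-s|\geq|s_0|/L$. By Taylor's formula at $s$ and \eqref{harnack},
$$2Ls_0^2\geq\Gamma(s_0)\geq b\,|\Gamma'(s)|+(b-1+e^{-b})\,\Gamma''(s)\geq b\,|\Gamma'(s)|+\frac{b^2}{2+b}\,\Gamma''(s).$$
Hence $|\Gamma'|\leq2L^2T$ and $\Gamma''\leq4L^3T$ on $I_0$. Using \eqref{harnack} again, we get $|\Gamma'|\leq6L^3Te^{2\ell}$ on $I_{2\ell}$, which is enough when $L$ is large. By Lemma \ref{gain} and \eqref{smallgain}, the integral of $q$ over $I_{2\ell}$ is at most $CU^3L^2/N^2$. Since $N=Te^L$, this is the second claim.
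\end{proof}

\noindent{\bf Second step: approximation of the square root.}
\smallskip

Let $\kappa(t)=\ln\frac1t-\frac{1-t^2}2$ for $0\leq t\leq1$, and $\kappa(t)=0$ for $t>1$. This function is nonnegative and $\int_0^1\kappa=\frac23$. So
$$\rho(\sigma)=\frac3{4R}\sum_k\kappa\Big(\frac{|\sigma-\sigma_k|}R\Big)$$
is the density of the points $\sigma_k$, averaged at the scale $R$ with a kernel of integral $1$.

\begin{proposition}\label{density}
Consider a half-step of $S$ and a point $\sigma\in\R$ such that
$$\int_{\sigma-\ell}^{\sigma+\ell}q(s)\,ds\leq\varepsilon^2:=e^{-2L+11\ell}.$$
If $L$ is large enough, then $\rho(\sigma)\geq L/\pi^2-CL^{3/4}$.
\end{proposition}

\begin{proof}
Let $W=[\sigma-\ell,\sigma+\ell]$. We introduce the meromorphic functions
$$g_\pm(z)=e^{\mp(z/2+\Delta(\sigma))}\,\frac{F^\pm(z)}{F(z)},\qquad H=\Big(\frac{g_++g_-}2\Big)^2-1 .$$
Both $g_+$ and $g_-$ will be close to $1$ on $W$. Taking their mean squares the error, as in Heron's method for square roots.

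The poles of $H$ are zeros of $F$, with at most twice their multiplicity. On the line $\operatorname{Im}z=\pi$, the functions $F$ and $F^\pm$ are real, so that $g_\pm$ are purely imaginary. Therefore
\begin{equation}\label{top}
H\leq-1\quad\mbox{on the line }\operatorname{Im}z=\pi,
\end{equation}
and $|H|$ is symmetric with respect to this line.

\smallskip
\emph{(a) $H$ is small on $W$.} Let $X=\int_W|\Delta'|$. The Cauchy--Schwarz inequality gives $X^2\leq2\varepsilon^2(2\ell+X)$. So $X\leq1$ and $X^2\leq6\ell\varepsilon^2$. For real $s$ we have $\Gamma^\pm-\Gamma=\pm\Delta-G/2$, and hence
$$g_\pm(s)=e^{\pm(\Delta(s)-\Delta(\sigma))-G(s)/2},\qquad H(s)=e^{-G(s)}\cosh^2\big(\Delta(s)-\Delta(\sigma)\big)-1 .$$
On $W$, this gives $g_\pm\leq e$ and $|H|\leq2X^2+G$. Consequently
\begin{equation}\label{bottom}
\int_W|H(s)|\,ds\leq25\,\ell^2\varepsilon^2 .
\end{equation}
By \eqref{flux}, the integral of $\theta*D$ over any unit interval in $W$ is at most $3$. So \eqref{harnack} gives
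\begin{equation}\label{Dbound}
\theta*D\leq9\quad\mbox{on }W.
\end{equation}

\smallskip
\emph{(b) $H$ is not too large above $W$.} Let $z=s+iy$, with $s\in W$ and $0\leq y<\pi$. We integrate \eqref{logder} from $s$ to $z$, and find
$$\ln|g_\pm(z)|-\ln g_\pm(s)=\pm\operatorname{Re}\int_\R\Big(\frac1{1+e^{\tau-z}}-\frac1{1+e^{\tau-s}}\Big)D^\pm(\tau)\,d\tau .$$
With $v=\tau-s$, we have $|1+e^{\tau-z}|=(1+e^v)\,\omega(v,y)$, where
$$\omega(v,y)^2=\cos^2\frac y2+\tanh^2\frac v2\,\sin^2\frac y2 .$$
So the difference in the integral has modulus at most $2\theta(v)/\omega(v,y)$. It follows that
\begin{equation}\label{crude}
\ln|H(z)|\leq3+2V(z),\qquad V(z)=2\int_\R\frac{\theta(\tau-s)D(\tau)}{\omega(\tau-s,y)}\,d\tau .
\end{equation}
Since $\omega\geq\max(\cos\frac y2,\tanh\frac{|v|}2)$, we have both
$$\omega\geq\frac{\pi-y}\pi\qquad\mbox{and}\qquad\omega\geq\frac15\min\big(1,|z-\tau-i\pi|\big).$$
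The first bound and \eqref{Dbound} give
\begin{equation}\label{V1}
V(z)\leq\frac{18\pi}{\pi-y}.
\end{equation}
Let $\mathcal D$ be the disc with center $\sigma+i\pi$ and radius $R$, and let $\mathcal D^-$ be its lower half. For every $\tau$, the mean of $|z-\tau-i\pi|^{-1}$ over $\mathcal D^-$ is at most $4/R$. Moreover $\theta(\tau-s)\leq e\,\theta(\tau-\sigma)$ on $\mathcal D^-$. So the second bound and \eqref{Dbound} give
\begin{equation}\label{V2}
\frac1{|\mathcal D^-|}\iint_{\mathcal D^-}V\leq\frac CR .
\end{equation}

\smallskip
\emph{(c) Propagation of the smallness.} Let $r=L^{-1/2}$ and $a=2L/\pi$, and let $\mathcal R$ be the rectangle $W\times[0,\pi-r]$. The function $H$ is holomorphic near $\mathcal R$, and $|H|\leq e^{C\sqrt L}$ on $\mathcal R$ by \eqref{crude} and \eqref{V1}. For $z=s+iy\in\mathcal D^-$ with $y\leq\pi-2r$, we write
$$H(z)=\frac1{2\pi i}\int_{\partial\mathcal R}H(\zeta)\,e^{ia(\zeta-z)-(\zeta-z)^2}\,\frac{d\zeta}{\zeta-z}.$$
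Here $|\zeta-z|\geq r$, and the exponential has modulus at most
$$\exp\big(a(y-\operatorname{Im}\zeta)+\pi^2-(\operatorname{Re}\zeta-s)^2\big).$$
Each side of $\mathcal R$ contributes at most $\exp(ay-2L+C\sqrt L)$. For the lower side this follows from \eqref{bottom}. For the upper side it follows from $a(\pi-r)\geq2L-\sqrt L$, and for the vertical sides from $(\ell-1)^2\geq4L-4\sqrt L$.

When $y>\pi-2r$ we use \eqref{crude} instead, and note that $a(\pi-y)\leq C\sqrt L$. In both cases,
\begin{equation}\label{interior}
\ln|H(z)|\leq-\frac{2L}\pi(\pi-y)+C\sqrt L+2V(z),\qquad z\in\mathcal D^- .
\end{equation}

\smallskip
\emph{(d) Counting the poles.} We may assume that $\sigma$ is not one of the $\sigma_k$, since otherwise $\rho(\sigma)=\infty$. We apply Jensen's formula to $H$ on the circles with center $\sigma+i\pi$ and radius at most $R$, discard the zeros of $H$, and average with respect to area. Since $\int_t^12u\ln(u/t)\,du=\kappa(t)$, the result is
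$$\ln|H(\sigma+i\pi)|\leq\frac1{|\mathcal D|}\iint_{\mathcal D}\ln|H|+2\sum_k\kappa\Big(\frac{|\sigma-\sigma_k|}R\Big).$$
The left side is nonnegative by \eqref{top}. By symmetry, the mean over $\mathcal D$ equals the mean over $\mathcal D^-$, and the mean of $\pi-y$ over $\mathcal D^-$ is $4R/(3\pi)$. So \eqref{interior} and \eqref{V2} give
$$2\sum_k\kappa\Big(\frac{|\sigma-\sigma_k|}R\Big)\geq\frac{8RL}{3\pi^2}-C\sqrt L .$$
We multiply by $3/(8R)$ to conclude.
\end{proof}

\noindent{\bf Third step: proofs of \eqref{lower} and of Theorem \ref{maind}.}
\smallskip

Let $S$ be given by Lemma \ref{select}. We say that $\sigma\in I_\ell$ is good if it satisfies the assumption of Proposition \ref{density}. For large $L$,
$$\int_{I_\ell}\Big(\int_{\sigma-\ell}^{\sigma+\ell}q\Big)d\sigma\leq2\ell\int_{I_{2\ell}}q\leq Te^{10\ell-2L}.$$
So the points of $I_\ell$ that are not good form a set of measure at most $Te^{-\ell}$. Let $w=w_{s_0}$. Since $\int_{|v|>\ell}\theta\leq2e^{-\ell}$, we have
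$$\int_{I_\ell}w\geq(1-2e^{-\ell})\int_{I_0}|s_0-t|\,dt=(1-2e^{-\ell})(1-L^{-2})\frac{s_0^2}2 .$$
Together with \eqref{wbounds}, this shows that the integral of $w$ over the good points is at least $(1-2L^{-2})s_0^2/2$. Finally, $w$ varies by a factor at most $e^R$ within distance $R$. So by \eqref{weight} and Proposition \ref{density},
$$\Gamma_S(s_0)=\sum_kw(\sigma_k)\geq e^{-R}\int_\R w\rho\geq e^{-R}\Big(\frac L{\pi^2}-CL^{3/4}\Big)(1-2L^{-2})\frac{s_0^2}2 .$$
Since $RL=L^{3/4}$ and $\Gamma_{S_0}(s_0)\geq\Gamma_S(s_0)-4s_0^2$, the inequality \eqref{lower} is proved. The statement on intervals is proved in Example 1 below.

\medskip

We turn to Theorem \ref{maind}. Fix $s$, and define the nonincreasing functions
$$\varphi_d(b)=\inf\Big\{\frac{\Gamma_{S,\Omega}(s)}{|S||\Omega|}:\ S,\Omega\subset\R^d,\ 0<|S||\Omega|\leq b\Big\}.$$
We first bound $\varphi_1$. By Lemma \ref{submod}, it suffices to consider bounded sets $S$, and the ratio does not increase when $S$ is replaced by a union of disjoint translates. We can choose their number so that $|S||\Omega|$ falls in $[b,2b]$. As $2\pi^2<25$, the inequality \eqref{lower} gives, for a suitable $C_0$,
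\begin{equation}\label{phi1}
\varphi_1(b)\geq\frac{s^2}{50\,b}\ln\frac b{1+|s|},\qquad b\geq C_0(1+|s|).
\end{equation}

Next we prove by induction on $d$ that
\begin{equation}\label{induction}
\varphi_d(4^{1-d}b^d)\geq6^{1-d}\varphi_1(b),\qquad b>0.
\end{equation}
Let $d\geq2$ and $N=|S||\Omega|\leq4^{1-d}b^d$. We use Lemma \ref{slicing} with $d_1=1$. Define $t_0,u_0>0$ by
$$\int_{t_0}^\infty|B_t|\,dt=\frac{|S|}2,\qquad\int_{u_0}^\infty|A_t|\,dt=\frac{|\Omega|}2 .$$
For $t\geq t_0$ we have $|B_t|\leq|S|/(2t_0)$. Since $\int(|\Omega_\xi|-u_0)_+d\xi=|\Omega|/2$, the slices with $|\Omega_\xi|>4u_0$ carry at most two thirds of the measure of $\Omega$. In the first inequality of Lemma \ref{slicing}, we keep only $t\geq t_0$ and the slices with $|\Omega_\xi|\leq4u_0$. We treat the second inequality in the same way. This gives
$$\Gamma_{S,\Omega}(s)\geq\frac N6\,\varphi_{d-1}\Big(\frac{2|S|u_0}{t_0}\Big)\qquad\mbox{and}\qquad\Gamma_{S,\Omega}(s)\geq\frac N6\,\varphi_1\Big(\frac{2|\Omega|t_0}{u_0}\Big).$$
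The product of the two arguments is $4N\leq4^{2-d}b^{d-1}\cdot b$. So either the first one is at most $4^{2-d}b^{d-1}$, or the second one is at most $b$. In both cases \eqref{induction} follows. Theorem \ref{maind} is obtained from \eqref{phi1} and \eqref{induction} with $b=4N^{1/d}$, because $200\cdot6^{d-1}\leq6^{d+2}$. \qed

\begin{proof}[Proof of Corollary \ref{decay}]
Let $m=|n-N|$ and $s\geq1$. If $n\geq N$, we bound $\ln(1+(e^s-1)\lambda_k)$ by $s$ for $k<n$, and by $e^s\lambda_k$ for $k\geq n$. If $n\leq N$, we bound $\ln(1+(e^{-s}-1)\lambda_k)$ by $-s+e^s(1-\lambda_k)$ for $k<n$, and by $0$ for $k\geq n$. With the corresponding sign,
$$\Gamma(\pm s)\leq ms+e^s\delta_n .$$
Take $s=1+K\mu/\Lambda$, where $K>2\pi^2$ if $d=1$ and $K=2\cdot6^{d+2}$ otherwise. If $\Lambda\geq K$, then $1+s\leq2(1+\mu)$. So for $\Lambda$ large enough, Theorems \ref{main} and \ref{maind} give
$$\Gamma(\pm s)\geq K^{-1}s^2N^{1-1/d}\Lambda\geq sN^{1-1/d}(1+\mu)\geq s(1+m).$$
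Hence $\delta_n\geq e^{-s}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{entropy}]
The bounds for the variance follow by letting $s\to0$, since $\Gamma''(0)=\sum\lambda_n(1-\lambda_n)$. For the entropy we use the identity
$$h(\lambda)=\int_\R\big(\ln(1+(e^s-1)\lambda)-s\lambda\big)\frac{ds}{4\sinh^2(s/2)} .$$
It holds because both sides vanish at $0$ and $1$ and have second derivative $-1/(\lambda(1-\lambda))$. Therefore
$$\sum_nh(\lambda_n)=\int_\R\frac{\Gamma(s)\,ds}{4\sinh^2(s/2)},\qquad\mbox{while}\qquad\int_\R\frac{s^2}{2\pi^2}\,\frac{ds}{4\sinh^2(s/2)}=\frac13 .$$
We apply \eqref{lower} for $|s|\leq\ln N$ when $d=1$, and Theorem \ref{maind} for $|s|\leq1$ in general.
\end{proof}

\noindent{\bf Final discussion and comments:}
\smallskip

Theorem \ref{main} is asymptotic. We do not prove that intervals minimize $\Gamma(s)$, or maximize $\lambda_0$, exactly for each value of $N$. When $|s|$ is a small fixed multiple of $N$, it gives the right order but not the sharp constant, and it says nothing for larger $|s|$. In particular it does not give the best constant in Nazarov's inequality. The error term $L^{3/4}$ has not been optimized, and the constant of Theorem \ref{maind} is certainly not sharp.

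The factor $2$ between Corollary \ref{decay} and \eqref{BK} comes from passing from an integrated count to a single threshold. The same kind of loss occurs when the Berezin--Li--Yau inequality is used to approach P\'olya's conjecture. We expect that $K_1$ can be taken arbitrarily close to $\pi^2$, but we have no proof of this.

\section{Examples}

We now show that the results of Section 3 are optimal in the sense claimed, and we give their discrete counterpart.

\vskip 0.3cm
\noindent{\bf Example 1: intervals.} We prove the last statement of Theorem \ref{main}. Let $S=[0,N]$ and $\Omega=[0,1]$. For a real Lipschitz function $\phi$ with compact support, put
$$f(r)=\ln\det\big(I+\Pi_{[0,r]}(e^\phi-1)\Pi_{[0,r]}\big)-r\int\phi .$$
The Kac--Akhiezer formula \cite[Chapter 10]{BS} states that $f(r)\to\int_0^\infty t|\widehat\phi(t)|^2dt$ as $r\to\infty$. The increment $f(r+1)-f(r)$ is nonincreasing in $r$. Indeed, up to a constant, it is the logarithm of the determinant of the Schur complement of $e^\phi$ on the frequencies $[0,1]$, given the frequencies $[-r,0]$. As $f$ has a finite limit, these increments are nonnegative, and $f(1)$ is at most this limit.

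Let $0<|s|\leq N/2$. We take for $\phi$ the product of $s$ with the convolution of two functions: the indicator of the interval of length $N+s$ concentric with $S$, and $|s|^{-1}\mathbf 1_{[-|s|/2,|s|/2]}$. For both signs of $s$ we have $\phi\geq s\mathbf 1_S$ and $\int\phi=sN+s^2$. Since the determinant increases with $\phi$,
$$\Gamma(s)\leq s^2+\frac{s^2}{\pi^2}\int_0^\infty\frac{\sin^2(\pi(N+s)t)}t\Big(\frac{\sin\pi st}{\pi st}\Big)^2dt\leq\frac{s^2}{2\pi^2}\Big(\ln\frac N{|s|}+C\Big).$$
This is the required bound if $|s|\geq1/L$. If $|s|<1/L$, then \eqref{harnack} gives $\Gamma(s)/s^2\leq e^{2/L}L^2\,\Gamma(1/L)$, and we apply the last inequality at the point $1/L$.

\vskip 0.3cm
\noindent{\bf Example 2: cubes.} Let $S=[0,b]^d$ and $\Omega=[0,1]^d$, and let $T=1+|s|\leq b/C_0$. By the estimates for two cubes in \cite{KDL}, for $t\geq T$ the number of eigenvalues with $\lambda(1-\lambda)>e^{-t}$ is at most a constant $C_d$ times $b^{d-1}t\ln(b/T)+t^d$. On the other hand, \eqref{harnack} and \eqref{wbounds} give
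$$w_s(\sigma_k)\leq\frac{2s^2}T\min\big(1,e^{2T}\lambda_k(1-\lambda_k)\big).$$
Summing over $k$, we find $\Gamma(s)\leq C_d'\,s^2b^{d-1}\ln(b/T)$. So the order in Theorem \ref{maind} cannot be improved anywhere in its range.

\vskip 0.3cm
\noindent{\bf Example 3: scattered sets.} Let $\Omega=[0,1]$, and let $S$ consist of $k$ intervals of length $N/k$. When their mutual distances tend to infinity, the operator decouples, and $\lambda_0$ tends to a limit at most $N/k$. So for a given $N$, all the eigenvalues can be made as small as we like. There is therefore no universal lower bound for a single eigenvalue, or for the number of eigenvalues in a fixed interval $(\varepsilon,1-\varepsilon)$. This is why the results are stated for determinants and for sums.

\vskip 0.3cm
\noindent{\bf Example 4: Toeplitz matrices.} Let $S\subset\R/\mathbb Z$ be measurable, and let $\Omega\subset\mathbb Z$ be any set with $n$ elements. Define $\Gamma$ by \eqref{defGamma}, with $N=n|S|$ and with the matrix $\big(\widehat{\mathbf 1_S}(j-k)\big)_{j,k\in\Omega}$ in place of $\Q_{S,\Omega}$. Then \eqref{lower} holds with
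$$L=\ln\frac{n\min(|S|,1-|S|)}{1+|s|}.$$
Indeed, passing to the complement of $S$ changes $\Gamma(s)$ into $\Gamma(-s)$, so we may assume that $|S|\leq\frac12$. We measure subsets of the circle by $n|\cdot|$. The proof of Section 3 then applies without change, provided that every set $S'$ with $N/2\leq n|S'|\leq3N/2$ has a half-step. The continuous function $a\mapsto n|S'\setminus(S'+a)|$ vanishes at $0$, and its mean is $n|S'|(1-|S'|)\geq N/8$. So it does take the value $\frac12$.

As in Corollary \ref{entropy}, it follows that any $n$ sites of a translation invariant free fermion chain, with any Fermi sea of fixed measure in $(0,1)$, have entanglement entropy at least $(\frac13-o(1))\ln n$. For blocks of consecutive sites, logarithmic lower bounds go back to \cite{FHM}.

\begin{thebibliography}{99}
\small

\bibitem{AS} L. D. Abreu and M. Speckbacher, Optimal concentration in the Paley--Wiener space, arXiv:2607.19192.

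\bibitem{Ak} N. I. Akhiezer, {\it Elements of the Theory of Elliptic Functions}, Amer. Math. Soc., 1990.

\bibitem{AB} W. O. Amrein and A. M. Berthier, On support properties of $L^p$-functions and their Fourier transforms, J. Funct. Anal. 24 (1977), 258--267.

\bibitem{Az} A. Azimifard, Uniform sine-kernel determinant asymptotics, tail-side quantiles, and prolate eigenvalue bounds, arXiv:2608.15808.

\bibitem{BW} E. L. Basor and H. Widom, Toeplitz and Wiener--Hopf determinants with piecewise continuous symbols, J. Funct. Anal. 50 (1983), 387--413.

\bibitem{BK} A. Bonami and A. Karoui, Spectral decay of time and frequency limiting operator, Appl. Comput. Harmon. Anal. 42 (2017), 1--20; arXiv:1509.02646.

\bibitem{BDIK} T. Bothner, P. Deift, A. Its and I. Krasovsky, On the asymptotic behavior of a log gas in the bulk scaling limit in the presence of a varying external potential I, Comm. Math. Phys. 337 (2015), 1397--1463.

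\bibitem{BS} A. B\"ottcher and B. Silbermann, {\it Analysis of Toeplitz Operators}, 2nd ed., Springer, 2006.

\bibitem{CH} H. Casini and M. Huerta, A finite entanglement entropy and the c-theorem, Phys. Lett. B 600 (2004), 142--150.

\bibitem{DS} D. L. Donoho and P. B. Stark, Uncertainty principles and signal recovery, SIAM J. Appl. Math. 49 (1989), 906--931.

\bibitem{FHM} M. Fannes, B. Haegeman and M. Mosonyi, Entropy growth of shift-invariant states on a quantum spin chain, J. Math. Phys. 44 (2003), 6005--6019.

\bibitem{GK} D. Gioev and I. Klich, Entanglement entropy of fermions in any dimension and the Widom conjecture, Phys. Rev. Lett. 96 (2006), 100503.

\bibitem{Ja} Ph. Jaming, Nazarov's uncertainty principles in higher dimension, J. Approx. Theory 149 (2007), 30--41.

\bibitem{KRD} S. Karnik, J. Romberg and M. A. Davenport, Improved bounds for the eigenvalues of prolate spheroidal wave functions and discrete prolate spheroidal sequences, Appl. Comput. Harmon. Anal. 55 (2021), 97--128.

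\bibitem{Ke} J. H. B. Kemperman, On products of sets in a locally compact group, Fund. Math. 56 (1964), 51--68.

\bibitem{Ku} A. Kulikov, Sharp estimates for eigenvalues of localization operators before the plunge region, arXiv:2603.07407.

\bibitem{KDL} A. Kulikov and M. Dam Larsen, Sharp estimates for eigenvalues of localization operators with applications to area laws, arXiv:2603.23832.

\bibitem{LW} H. J. Landau and H. Widom, Eigenvalue distribution of time and frequency limiting, J. Math. Anal. Appl. 77 (1980), 469--481.

\bibitem{Lo} L. Lov\'asz, Submodular functions and convexity, in {\it Mathematical Programming: The State of the Art}, Springer, 1983, 235--257.

\bibitem{Na} F. L. Nazarov, Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type, St. Petersburg Math. J. 5 (1994), 663--717.

\bibitem{Ne} D. J. Newman, Rational approximation to $|x|$, Michigan Math. J. 11 (1964), 11--14.

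\bibitem{SP} D. Slepian and H. O. Pollak, Prolate spheroidal wave functions, Fourier analysis and uncertainty I, Bell System Tech. J. 40 (1961), 43--63.

\bibitem{So} A. V. Sobolev, Pseudo-differential operators with discontinuous symbols: Widom's conjecture, Mem. Amer. Math. Soc. 222 (2013), no. 1043.

\bibitem{Tao} T. Tao, An inverse theorem for an inequality of Kneser, Proc. Steklov Inst. Math. 303 (2018), 193--219.

\end{thebibliography}

\end{document}
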